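\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\bc}{\boldsymbol{c}}
\newcommand{\bh}{\boldsymbol{h}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bbeta}{\boldsymbol{\beta}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\mes}{mes}

\begin{document}

\title[Sums of four binary cubic forms]{On the asymptotic formula for sums of four binary cubic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the expected asymptotic formula, with a power saving, for the number of integral zeros of size at most $X$ of $\sum_{j=1}^4\Phi_j(x_j,y_j)$, where the $\Phi_j$ are arbitrary integral binary cubic forms with non-zero discriminants. Such a formula previously required five forms. For four forms, Br\"udern and Wooley had determined the number of zeros up to a factor $X^{\epsilon}$. The proof rests on a large values estimate at the level of Weyl's bound. To obtain it, we shift the variables by multiples of primes of a quadratic field and take a high moment of the resulting average of theta sums.
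\end{abstract}

\maketitle

\section{Introduction}

The Hasse principle for non-singular cubic forms in nine variables was proved by Hooley \cite{Ho1}, whose later treatment of eight variables \cite{Ho2} assumes a Riemann hypothesis for Hasse--Weil $L$-functions. For diagonal forms in eight variables, the methods of Vaughan \cite{Va} give an unconditional asymptotic formula that saves a power of a logarithm. Sums of binary cubic forms are the simplest forms beyond the diagonal ones. Their study by the circle method goes back to Chowla and Davenport \cite{CD}, and was continued by Br\"udern and Wooley \cite{BW}. Wooley \cite{Wo} extended the theory to binary forms of higher degree.

We are concerned here with sums of four binary cubic forms. Let $\Phi_1,\ldots,\Phi_4\in\Z[x,y]$ be cubic forms with non-zero discriminants, and write $N(X)$ for the number of solutions in $\Z^8\cap[-X,X]^8$ of
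\begin{equation}\label{equation}
\Phi_1(x_1,y_1)+\Phi_2(x_2,y_2)+\Phi_3(x_3,y_3)+\Phi_4(x_4,y_4)=0.
\end{equation}
Throughout the paper we put $\delta=10^{-6}$. This value has not been optimised.

\begin{theorem}\label{thm1}
There is a constant $\sigma>0$, depending on $\Phi_1,\ldots,\Phi_4$, such that
\begin{equation}\label{formula}
N(X)=\sigma X^5+O(X^{5-\delta}).
\end{equation}
\end{theorem}

The constant $\sigma$ is the product of the local densities. The proof gives the corresponding formula, uniformly, when the right hand side of (\ref{equation}) is replaced by any integer; see (\ref{general}).

Chowla and Davenport \cite{CD} showed that (\ref{equation}) has non-trivial solutions when one of the four forms is diagonal. Br\"udern and Wooley \cite{BW} removed this condition and proved that
\[
X^{5-\epsilon}\ll N(X)\ll X^{5+\epsilon}.
\]
As far as we know, these have remained the best bounds for general $\Phi_j$, and the asymptotic formula has been available only for five or more forms (see \cite{Wo}). Theorem \ref{thm1} closes the gap between the two bounds.

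Our method also gives the sharp form of Hua's lemma for a binary cubic form below the fourth moment.

\begin{theorem}\label{thm2}
Let $\Phi\in\Z[x,y]$ be a cubic form with non-zero discriminant. Whenever $p\geq 4-\delta$, one has
\[
\int_0^1\biggl|\sum_{|x|,|y|\leq X}e(\alpha\Phi(x,y))\biggr|^p d\alpha\ll X^{2p-3}.
\]
\end{theorem}

As usual, $e(z)=e^{2\pi iz}$ and $\T=\R/\Z$. The parameter $X$ is large, and statements involving $\epsilon$ hold for every $\epsilon>0$. Implied constants may depend on $\epsilon$, on the forms, and on the fields and other fixed data attached to them.

\section{Preliminary}\label{sec2}

This section reduces both theorems to two lemmas, one for the major arcs and one for the minor arcs. The letter $\Phi$ always denotes an integral binary cubic form with non-zero discriminant. Define
\[
f(\alpha)=\sum_{|x|,|y|\leq X}e(\alpha\Phi(x,y)),\qquad
v(\gamma)=\int_{[-1,1]^2}e(\gamma\Phi(\bx))\,d\bx,
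\]
and, for $\bc\in\Z^2$,
\[
S(q,a,\bc)=\sum_{\bx\bmod q}e\left(\frac{a\Phi(\bx)+\bc\cdot\bx}{q}\right),\qquad S(q,a)=S(q,a,\boldsymbol{0}).
\]
We write $f_j$, $v_j$ and $S_j$ when $\Phi=\Phi_j$.

We first record four known estimates. The first is the inequality of Chowla and Davenport \cite{CD}. If $(a,q)=1$ and $|\alpha-a/q|\leq q^{-2}$, then, uniformly in real polynomials $\phi$ of degree at most two,
\begin{equation}\label{CD}
\sum_{1\leq x,y\leq P}e(\alpha\Phi(x,y)+\phi(x,y))\ll P^{2+\epsilon}(q^{-1}+P^{-1}+qP^{-3})^{1/2}.
\end{equation}
After a translation of the variables, this applies to $f(\alpha)$.

The second is
\begin{equation}\label{second moment}
\int_{\T}|f(\alpha)|^2d\alpha\ll X^{2+\epsilon}.
\end{equation}
It follows from the \emph{divisor bound}, which we use in the following form. In a fixed number field, a non-zero integer with all conjugates at most $X^{O(1)}$ has $O(X^\epsilon)$ ideal divisors, and it has $O(X^{\epsilon})$ integral divisors with all conjugates at most $X^{O(1)}$. An integer multiple of $\Phi$ is a product of three non-proportional linear forms with algebraic integer coefficients. Hence $\Phi$ takes each non-zero value $O(X^\epsilon)$ times on $\Z^2\cap[-X,X]^2$. It vanishes $O(X)$ times, and (\ref{second moment}) follows.

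For the third estimate, write $q=q_1q_2$, where $q_1$ is the product of the primes dividing $q$ exactly once, so that $q_2$ is square-full. When $(a,q)=1$, one has
\begin{equation}\label{complete}
S(q,a,\bc)\ll q^{2+\epsilon}q_1^{-1}q_2^{-1/2},
\end{equation}
uniformly in $\bc$. Indeed, the sum factorises by the Chinese remainder theorem. The factor belonging to $q_2$ is $O(q_2^{3/2+\epsilon})$, by (\ref{CD}) with $P=q_2$. If a prime $\varpi\mid q_1$ does not divide $3\operatorname{disc}(\Phi)$, its factor is at most $4\varpi$ in modulus, by Deligne's bound for a polynomial with non-singular leading form \cite[Th\'eor\`eme 8.4]{De}.

Finally, van der Corput's third derivative test, applied in a direction in which $\Phi$ does not vanish, gives
\begin{equation}\label{integral}
v(\gamma)\ll(1+|\gamma|)^{-1/3}.
\end{equation}

Let $N(X;k)$ be the number of solutions in $\Z^8\cap[-X,X]^8$ of $\sum_j\Phi_j(x_j,y_j)=k$. Define the major arcs $\mathfrak{N}\subset\T$ to be the union of the disjoint arcs
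\[
|\alpha-a/q|\leq X^{1/10-3}\qquad(1\leq a\leq q\leq X^{1/10},\ (a,q)=1),
\]
and put $\mathfrak{n}=\T\setminus\mathfrak{N}$. Then
\begin{equation}\label{dissection}
N(X;k)=\biggl(\int_{\mathfrak{N}}+\int_{\mathfrak{n}}\biggr)\prod_{j=1}^4f_j(\alpha)\,e(-k\alpha)\,d\alpha.
\end{equation}
The singular series and the singular integral are
\[
\mathfrak{S}(k)=\sum_{q=1}^\infty q^{-8}\sum_{\substack{1\leq a\leq q\\(a,q)=1}}\prod_{j=1}^4S_j(q,a)\,e(-ak/q),\qquad
\mathfrak{J}(u)=\int_{\R}\prod_{j=1}^4v_j(\gamma)\,e(-u\gamma)\,d\gamma.
\]

\begin{lemma}\label{major}
Both $\mathfrak{S}(k)$ and $\mathfrak{J}(u)$ converge absolutely, and uniformly in $k\in\Z$ one has
\[
\int_{\mathfrak{N}}\prod_{j=1}^4f_j(\alpha)\,e(-k\alpha)\,d\alpha=\mathfrak{S}(k)\mathfrak{J}(kX^{-3})X^5+O(X^{5-1/30}).
\]
Moreover $\mathfrak{S}(0)\mathfrak{J}(0)>0$, and $\int_{\mathfrak{N}}|f|^p\,d\alpha\ll X^{2p-3}$ for each fixed $p>3$.
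\end{lemma}

\begin{proof}
Let $\alpha=a/q+z$ lie on one of the arcs of $\mathfrak{N}$. Splitting the sum into residue classes modulo $q$ and comparing each with an integral gives
\begin{equation}\label{approx}
f(\alpha)=q^{-2}S(q,a)X^2v(X^3z)+O(X^{6/5}).
\end{equation}
Since $\mes(\mathfrak{N})\ll X^{-27/10}$, the error terms contribute $O(X^{9/2})$ to the first integral. By (\ref{complete}), the $q$-th term of $\mathfrak{S}(k)$ is $O(q^{\epsilon}q_1^{-3}q_2^{-1})$, and this remains summable after multiplication by $q^{1/3}$. In view of (\ref{integral}), we may therefore complete both the series and the integral at a cost of $O(X^{5-1/30})$. The bound for the $p$-th moment also follows from (\ref{complete}), (\ref{integral}) and (\ref{approx}), because $\sum_q q^{\epsilon}q_1^{1-p}q_2^{1-p/2}$ and $\int_\R|v|^p$ converge for $p>3$ and small $\epsilon$.

Br\"udern and Wooley \cite{BW} proved that (\ref{equation}) has a non-trivial rational solution. The form in (\ref{equation}) is non-singular, so this solution is non-singular over every completion of $\Q$. By Hensel's lemma, every factor of the absolutely convergent Euler product for $\mathfrak{S}(0)$ is positive. By Fourier inversion,
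\[
\mathfrak{J}(0)=\lim_{\eta\to0+}(2\eta)^{-1}\operatorname{vol}\Bigl\{(\bx_1,\ldots,\bx_4)\in[-1,1]^8:\ \Bigl|\sum_j\Phi_j(\bx_j)\Bigr|\leq\eta\Bigr\}.
\]
This is positive by the implicit function theorem, since there is a non-singular real zero in the interior of the box.
\end{proof}

\begin{lemma}\label{minor}
One has
\[
\int_{\mathfrak{n}}|f(\alpha)|^4d\alpha\ll X^{5-\delta}.
\]
\end{lemma}

Lemma \ref{minor} is proved in section \ref{sec5}. Granted this lemma, H\"older's inequality, Lemma \ref{major} and (\ref{dissection}) give
\begin{equation}\label{general}
N(X;k)=\mathfrak{S}(k)\mathfrak{J}(kX^{-3})X^5+O(X^{5-\delta}),
\end{equation}
uniformly in $k$. The case $k=0$ is Theorem \ref{thm1}. For Theorem \ref{thm2}, the trivial bound $f\ll X^2$ lets us assume that $p=4-\delta$. By H\"older's inequality and (\ref{second moment}),
\[
\int_{\mathfrak{n}}|f|^p\,d\alpha\ll (X^{2+\epsilon})^{\delta/2}(X^{5-\delta})^{1-\delta/2}\ll X^{5-2\delta}=X^{2p-3},
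\]
and Lemma \ref{major} deals with $\mathfrak{N}$.

We now describe the proof of Lemma \ref{minor}. After pruning, we may suppose that $f(\alpha)\ll X^{3/2+\epsilon}$. By (\ref{second moment}), only the values of $|f|$ close to $X^{3/2}$ matter, and the set on which they occur has measure at most about $X^{-1}$. We must improve this measure by a power of $X$. We write $\Phi$ as the trace of a cube over a quadratic algebra, and difference with shifts $bh$, where $b$ runs over small primes. A large value of $f(\alpha)$ then forces the theta sums $\Theta(b\gamma)$ to correlate with a cubic phase in $b$, for many points $\gamma$ of the shape $\alpha h$. A high moment shows that such $\gamma$ occupy a subset of $\T^2$ of measure $O(X^{-6/5})$, and this is small enough to give the required gain.

Several ingredients have been used before. Birch and Davenport \cite{BD} studied Weyl's inequality for diagonalisable forms. Differencing along residue classes is Heath-Brown's $q$-analogue of van der Corput's method \cite{HB}. Ding, Li, Liu, Sun and Zhao \cite[section 4]{DLLSZ} average it over prime moduli, keeping the cubic phase, in their work on cubes of primes. The pairing of primes in the proof of Lemma \ref{key} is a device from Karatsuba's treatment of short Kloosterman sums \cite{Ka}, and Lemma \ref{tubes} is an $L^2$ argument for tubes in the manner of C\'ordoba \cite{Co}. The new step is Lemma \ref{key}, together with its use as a large values estimate.

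\section{Cubic exponential sums over quadratic fields}\label{sec3}

We begin by replacing the box with a Gaussian weight.

\begin{lemma}\label{smoothing}
Fix a positive definite quadratic form $\mathcal{Q}$ on $\R^2$, and put
\[
g(\alpha,\bbeta)=\sum_{\bx\in\Z^2}\exp(-\mathcal{Q}(\bx/X))\,e(\alpha\Phi(\bx)+\bbeta\cdot\bx).
\]
Then $f(\alpha)\ll(\log X)^2\sup_{\bbeta\in\R^2}|g(\alpha,\bbeta)|$.
\end{lemma}

\begin{proof}
Fix a smooth compactly supported function $\omega$ equal to $\exp(\mathcal{Q})$ on $[-1,1]^2$, and let $\mathcal{D}(\bbeta)=\sum_{|x|,|y|\leq X}e(-\beta_1x-\beta_2y)$. Fourier inversion gives
\[
f(\alpha)=\int_{\R^2}\int_{\T^2}\widehat{\omega}(\boldsymbol{\zeta})\,\mathcal{D}(\bbeta)\,g(\alpha,\bbeta+\boldsymbol{\zeta}/X)\,d\bbeta\,d\boldsymbol{\zeta}.
\]
The lemma follows, since $\int|\widehat\omega|\ll1$ and $\int|\mathcal{D}|\ll(\log X)^2$.
\end{proof}

Let $K$ be $\Q$ or a quadratic field, let $n\in\{1,2\}$ be its degree, and let $\cO$ be its ring of integers. Put $V=K\otimes_\Q\R$. The $n$ embeddings $\iota:K\to\mathbb{C}$ extend to $V$, and for $z\in V$ we write
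\[
|z|=\Bigl(\sum_\iota|\iota z|^2\Bigr)^{1/2},\qquad \Nm(z)=\prod_\iota|\iota z|,\qquad \|z\|=\min_{a\in\cO}|z-a|.
\]
Thus $|zz'|\leq|z||z'|$ and $\Nm(z)\leq|z|^n$. We also use $\Nm$ for the norm of an ideal, and $(a,q)$ for the ideal generated by $a$ and $q$. Distinct elements of a non-zero ideal $\mathfrak{a}$ are at distance at least $\Nm(\mathfrak{a})^{1/n}$, whence
\begin{equation}\label{ideal count}
\#\{z\in\mathfrak{a}:\ 0<|z|\leq R\}\ll R^n/\Nm(\mathfrak{a}).
\end{equation}
The different of $K$ is generated by a square root $\vartheta$ of its discriminant. Put $\psi(z)=e(\Tr(z/\vartheta))$. Every character of $V$ is of the form $z\mapsto\psi(\beta z)$ with $\beta\in V$, and this character is trivial on $\cO$ precisely when $\beta\in\cO$. We normalise Haar measure on $V$ so that $V/\cO$ has measure $1$. For non-zero $\lambda\in\cO$ and $\alpha\in\T$, define
\begin{equation}\label{def F}
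F_{K,\lambda}(\alpha)=\sup_{\beta\in V}\biggl|\sum_{z\in\cO}\exp\Bigl(-\frac{|z|^2}{2X^2}\Bigr)\psi(\alpha\lambda z^3+\beta z)\biggr|.
\end{equation}

\begin{lemma}\label{reduction}
There is a natural number $\ell$, depending only on $\Phi$, for which one of the following holds.
\begin{enumerate}
\item[(i)] There are a quadratic field $K$ and a non-zero $\lambda\in\cO$ such that $f(\ell\alpha)\ll X^\epsilon F_{K,\lambda}(\alpha)$ for all $\alpha$.
\item[(ii)] There are non-zero integers $\lambda_1,\lambda_2$ such that $f(\ell\alpha)\ll X^\epsilon F_{\Q,\lambda_1}(\alpha)F_{\Q,\lambda_2}(\alpha)$ for all $\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $\mathbb{C}$, the form $\Phi$ is equivalent to $x^3+y^3$, whose Hessian is a non-zero multiple of $xy$. Hence the Hessian of $\Phi$ has non-proportional linear factors $L_1,L_2$, and $\Phi=\kappa_1L_1^3+\kappa_2L_2^3$ with uniquely determined non-zero $\kappa_1,\kappa_2$.

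Suppose that the Hessian is irreducible over $\Q$, with splitting field $K$. Choose $L_1$ with coefficients in $\cO$, and let $L_2$ be its conjugate. By uniqueness, $\kappa_1$ and $\kappa_2$ are conjugate elements of $K$. Therefore $\ell\Phi=\Tr(\lambda L_1^3/\vartheta)$ for suitable $\ell\in\mathbb{N}$ and $\lambda\in\cO\setminus\{0\}$. Apply Lemma \ref{smoothing} with $\mathcal{Q}=|L_1|^2/2$, and substitute $z=L_1(\bx)$. Then $z$ runs over a subgroup of finite index in $\cO$, whose indicator function is an average of characters $\psi(\beta z)$. This gives (i).

If the Hessian is reducible, then $\ell\Phi=\lambda_1L_1^3+\lambda_2L_2^3$ with integral $L_i$ and $\lambda_i$. The same argument, with $\mathcal{Q}=(L_1^2+L_2^2)/2$ and with $\Z^2$ in place of $\cO$, gives (ii).
\end{proof}

Until the end of section \ref{sec4}, the field $K$ and the element $\lambda$ are fixed. We introduce the parameters
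\begin{equation}\label{parameters}
M=X^{1/300},\qquad U=X^{10\delta},\qquad Y=XM^{1/2},\qquad H=XM^{-1}\log X.
\end{equation}
By the prime ideal theorem for ideal classes, there are $\gg M^n/\log M$ principal prime ideals of $\cO$ with norm in $[M^n,2M^n]$. By the unit theorem, each has a generator $b$ with $|\iota b|\asymp M$ for all $\iota$. Choose one such generator for each ideal, and let $\mathcal{P}$ be the set of these generators. For $\gamma\in V/\cO$, define the theta sum
\[
\Theta(\gamma)=\sum_{y\in\cO}\exp(-|y|^2/X^2)\,\psi(\gamma y^2).
\]

There is a constant $C\geq4$, depending only on $K$, such that for every $\gamma\in V$ one can find $a,q\in\cO$ with
\begin{equation}\label{dirichlet}
0<|q|\leq CY,\qquad |q\gamma-a|\leq C/Y,\qquad \Nm(a,q)\leq C.
\end{equation}
The box principle supplies a pair satisfying the first two conditions. If $\mathfrak{g}=(a,q)$, then Minkowski's theorem gives a non-zero $\kappa\in\mathfrak{g}^{-1}$ with $|\kappa|\ll\Nm(\mathfrak{g})^{-1/n}\leq1$. The pair $\kappa a,\kappa q$ then satisfies all three conditions, once $C$ is enlarged. We call $\gamma$ \emph{regular} if (\ref{dirichlet}) has a solution with
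\begin{equation}\label{regular}
\Nm(q)\geq Y^n/U.
\end{equation}
This property depends only on $\gamma$ modulo $\cO$.

Let $\mathfrak{k}$ be the set of $\alpha\in\T$ for which there are coprime rational integers $d,r$ with
\[
|\alpha-d/r|\leq r^{-2}\qquad\text{and}\qquad X^{1+1/200}\leq r\leq X^{2-1/200}.
\]

\begin{lemma}\label{mean square}
Let $\alpha\in\mathfrak{k}$. Then
\begin{equation}\label{theta mean square}
\sum_{b\in\mathcal{P}}\sum_{\substack{h\in\cO\\0<|h|\leq H}}|\Theta(6\alpha\lambda hb)|^2\ll X^{2n+\epsilon}.
\end{equation}
Moreover, there are $O(X^\epsilon H^nU^{-1/2})$ elements $h\in\cO$ with $0<|h|\leq H$ for which $6\alpha\lambda h$ is not regular.
\end{lemma}

\begin{proof}
Suppose that $1\leq W\leq X^{1+1/200}$ and $R\geq X^{2-1/200}$. An interval of length $O(R)$ contains $\ll(R/r+1)(r/W+1)\ll R/W$ integers $k$ for which $\alpha k$ is within $O(1/W)$ of an integer. We apply this to each coordinate with respect to an integral basis. For every ball $B\subset V$ of radius $O(R)$, we obtain
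\begin{equation}\label{bohr}
\#\{\mu\in\cO\cap B:\ \|\alpha\mu\|\ll 1/W\}\ll(R/W)^n.
\end{equation}

Expand $|\Theta(\gamma)|^2$, and write the two variables as $y+u$ and $y$. Since $|y+u|^2+|y|^2=2|y+u/2|^2+|u|^2/2$, Poisson summation in $y$ gives, for some constant $c>0$,
\begin{align*}
|\Theta(\gamma)|^2&\ll X^n\sum_{u\in\cO}\exp\Bigl(-\frac{|u|^2}{2X^2}-cX^2\|2\gamma u\|^2\Bigr)\\
&\ll X^n\,\#\{u\in\cO:\ |u|\leq X\log X,\ \|2\gamma u\|\leq X^{-1}\log X\}.
\end{align*}
The term $u=0$ contributes $O((XMH)^n)$ to (\ref{theta mean square}), which is acceptable. For $u\neq0$, put $\mu=12\lambda hbu$. Then $0<|\mu|\ll(X\log X)^2$ and $\|\alpha\mu\|\leq X^{-1}\log X$. By (\ref{bohr}) there are $O(X^{n+\epsilon})$ such $\mu$, and by the divisor bound each arises from $O(X^\epsilon)$ triples $h,b,u$. This proves (\ref{theta mean square}).

Suppose next that $\gamma=6\alpha\lambda h$ is not regular, and choose $q$ as in (\ref{dirichlet}). Then $|\iota q|\leq YU^{-1/2}$ for some $\iota$. Hence $\mu=6\lambda hq$ satisfies
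\[
0<|\mu|\ll YH,\qquad \min_\iota|\iota\mu|\ll YHU^{-1/2},\qquad\|\alpha\mu\|\leq C/Y.
\]
The region defined by the first two conditions is covered by $O(U^{(n-1)/2})$ balls of radius $R=YHU^{-1/2}$. By (\ref{parameters}), we may apply (\ref{bohr}) with this $R$ and with $W=Y$. There are thus $O(H^nU^{-1/2})$ possibilities for $\mu$, and each has $O(X^\epsilon)$ admissible divisors $h$.
\end{proof}

\section{Shifting the variables by multiples of primes}\label{sec4}

In this section we bound $F_{K,\lambda}(\alpha)$ in terms of the maximal function
\begin{equation}\label{def T}
T(\gamma)=\sup_{\theta_1,\theta_3\in V}\biggl|\sum_{b\in\mathcal{P}}\psi(\theta_3b^3+\theta_1b)\,\Theta(b\gamma)\biggr|.
\end{equation}
A theta sum typically has size $X^{n/2}$. With no cancellation over $b$, the sum in (\ref{def T}) would therefore have size about $X^{n/2}M^n$. Put
\[
\Omega=X^{n/2}M^nU^{-1},
\]
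and let $\mathcal{B}$ be the set of regular $\gamma\in V/\cO$ with $T(\gamma)>\Omega$.

\begin{lemma}\label{key}
The set $\mathcal{B}$ can be covered by $O(X^{7n/5})$ balls of radius $X^{-2}$.
\end{lemma}

\begin{proof}
Let $\mathcal{F}$ be the set of pairs consisting of an element $q\in\cO$ and a class $a$ modulo $q$, with
\[
|q|\leq CY,\qquad \Nm(q)\geq Y^n/U,\qquad \Nm(a,q)\leq C.
\]
For such $q$, every conjugate has modulus $\gg Y/U$. Each regular $\gamma$ has the shape $\gamma=(a+t)/q$, where the pair $q,a$ lies in $\mathcal{F}$ and $|t|\leq C/Y$. Since $|t/q|\ll UY^{-2}$, the point $\gamma$ lies within $X^{-2}$ of $a/q$. It therefore suffices to show that only $O(X^{7n/5})$ pairs in $\mathcal{F}$ arise from points of $\mathcal{B}$.

\smallskip
\noindent\emph{Step 1: Poisson summation.}
For $\gamma=(a+t)/q$ as above and $b\in\mathcal{P}$, Poisson summation in residue classes modulo $q$ gives
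\begin{equation}\label{poisson}
\Theta(b\gamma)=\Nm(q)^{-1}\sum_{m\in\cO}G(ab,m)\,I_t(b,m),
\end{equation}
where
\[
G(c,m)=\sum_{y\bmod q}\psi\Bigl(\frac{cy^2+my}{q}\Bigr),\qquad
I_t(b,m)=\int_V\exp\Bigl(-\frac{|x|^2}{X^2}\Bigr)\psi\Bigl(\frac{btx^2-mx}{q}\Bigr)dx.
\]
The integral $I_t(b,m)$ does not depend on $a$. We have $|X^2bt/q|\ll U$ and $|Xm/q|\gg|m|M^{-1/2}$. After rescaling by $X$ and integrating by parts, we find that for each fixed $A>0$,
\begin{equation}\label{I bound}
I_t(b,m)\ll_A X^n\bigl(1+|m|U^{-1}M^{-1/2}\bigr)^{-A}.
\end{equation}
Comparing the integrands also gives
\begin{equation}\label{I lipschitz}
I_t(b,m)-I_{t'}(b,m)\ll X^{n+2}|b(t-t')/q|\ll X^nUY|t-t'|.
\end{equation}
Put
\[
Z=U^2M^{1/2}\qquad\text{and}\qquad\Lambda=X^{n/2}M^{-n/4}U^{1/2}.
\]
Then $X^n\Nm(q)^{-1/2}\leq\Lambda$, and since $n\leq 2$ we have
\begin{equation}\label{ratio}
\Lambda Z^n\leq\Omega M^{-3n/4}U^{11/2}.
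\end{equation}
By (\ref{I bound}) with $A$ large, the terms of (\ref{poisson}) with $|m|>Z$ contribute $O(X^{-1})$. Squaring the Gauss sum shows that
\begin{equation}\label{gauss bound}
|G(c,m)|^2\leq\Nm(q)\,\#\{u\bmod q:\ 2cu\equiv0\bmod q\}=\Nm(q)\Nm(2c,q).
\end{equation}
Thus each term $\Nm(q)^{-1}G(ab,m)I_t(b,m)$ is $O(\Lambda)$ when $b\nmid q$, and is $O(\Lambda M^{n/2})$ when $b\mid q$.

\smallskip
\noindent\emph{Step 2: discretising the supremum.}
Choose an $M^{-4}$-net for $\theta_3\in V/\cO$, an $M^{-2}$-net for $\theta_1\in V/\cO$, and an $(MUY)^{-1}$-net for $t$ in the ball $|t|\leq C/Y$. Let $\mathcal{S}$ be the product of these nets. It is independent of $q$ and $a$, and we may suppose that $\#\mathcal{S}\ll M^{8n}$. For $\tau=(\theta_3,\theta_1,t)\in\mathcal{S}$, define
\[
D_\tau(q,a)=\Nm(q)^{-1}\sum_{\substack{b\in\mathcal{P}\\b\nmid q}}\ \sum_{0<|m|\leq Z}\psi(\theta_3b^3+\theta_1b)\,G(ab,m)\,I_t(b,m).
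\]

Insert (\ref{poisson}) into (\ref{def T}). Only $O(1)$ elements of $\mathcal{P}$ divide $q$, and they contribute $O(\Lambda Z^nM^{n/2})$. The remaining terms with $m=0$ contribute $O(\Lambda M^n)$. By (\ref{I lipschitz}), moving $(\theta_3,\theta_1,t)$ to a nearest point of $\mathcal{S}$ costs $O(\Lambda Z^nM^{n-1})$. All these errors are $O(\Lambda Z^nM^{n/2})$, which is $o(\Omega)$ by (\ref{ratio}) and (\ref{parameters}). Hence every pair arising from a point of $\mathcal{B}$ satisfies
\begin{equation}\label{large D}
|D_\tau(q,a)|\geq\Omega/2\qquad\text{for some }\tau\in\mathcal{S}.
\end{equation}

\smallskip
\noindent\emph{Step 3: the sum over $a$.}
Put $s=200$, so that $M^s=X^{2/3}$. Fix $\tau\in\mathcal{S}$, and consider
\[
\Xi=\sum_{\mathcal{F}}|D_\tau(q,a)|^{2s}.
\]
For a given $q$, write $q\cO=\mathfrak{q}_0\mathfrak{q}_1$, where the prime factors of $\mathfrak{q}_0$ have norm at most $C$ and those of $\mathfrak{q}_1$ have norm greater than $C$. As $C\geq4$, the ideal $\mathfrak{q}_1$ is coprime to $2$. Identify $\cO/q\cO$ with $R_0\times R_1$, where $R_i=\cO/\mathfrak{q}_i$. The condition $\Nm(a,q)\leq C$ says that the first component of $a$ satisfies $\Nm(a,\mathfrak{q}_0)\leq C$ and that the second is an arbitrary unit of $R_1$.

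The character $y\mapsto\psi(y/q)$ is a product of characters $\chi_i$ of $R_i$, and $\chi_i$ is non-trivial on every non-zero ideal of $R_i$. Correspondingly $G=G_0G_1$, where $G_i(c,m)=\sum_{y\in R_i}\chi_i(cy^2+my)$. As in (\ref{gauss bound}), one has $G_0(ab,m)\ll\Nm(\mathfrak{q}_0)^{1/2}$ and $|G_1(1,0)|=\Nm(\mathfrak{q}_1)^{1/2}$. For a unit $c$ of $R_1$, we complete the square and use the standard evaluation of quadratic Gauss sums to an odd modulus, obtaining
\[
G_1(c,m)=\Bigl(\frac{c}{\mathfrak{q}_1}\Bigr)G_1(1,0)\,\chi_1\bigl(-(4c)^{-1}m^2\bigr).
\]
Here the first factor is the quadratic residue symbol.

Expand $|D_\tau(q,a)|^{2s}$ as a sum over $b_1,\ldots,b_{2s}$ and $m_1,\ldots,m_{2s}$, and write
\[
\nu=b_1\cdots b_{2s}\biggl(\sum_{i=1}^{s}\frac{m_i^2}{b_i}-\sum_{i=s+1}^{2s}\frac{m_i^2}{b_i}\biggr)\in\cO.
\]
The symbol $(a/\mathfrak{q}_1)$ occurs to an even power. Each term therefore depends on the second component of $a$ only through $\chi_1(-(4ab_1\cdots b_{2s})^{-1}\nu)$. Summing over this component gives a Ramanujan sum, of modulus at most $\Nm(\nu,\mathfrak{q}_1)$. We sum trivially over the first component, and then drop the conditions $b_i\nmid q$ and (\ref{regular}). This gives
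\begin{equation}\label{Xi}
\Xi\ll\Lambda^{2s}\sum_{b_1,\ldots,b_{2s}\in\mathcal{P}}\ \sum_{0<|m_1|,\ldots,|m_{2s}|\leq Z}\ \sum_{0<|q|\leq CY}\Nm(\mathfrak{q}_0)\Nm(\nu,\mathfrak{q}_1).
\end{equation}

\smallskip
\noindent\emph{Step 4: the remaining sums.}
Suppose that $\nu\neq0$. The ideal $\mathfrak{a}=\mathfrak{q}_0\cdot(\nu,\mathfrak{q}_1)$ contains $q$. As $q$ varies, there are $(\log X)^{O(1)}$ possibilities for $\mathfrak{q}_0$, and by the divisor bound there are $O(X^\epsilon)$ possibilities for $(\nu,\mathfrak{q}_1)$. By (\ref{ideal count}), the innermost sum in (\ref{Xi}) is therefore $O(X^\epsilon Y^n)$. The number of choices for the $b_i$ and $m_i$ is $O((MZ)^{2ns})$.

When $\nu=0$, the innermost sum is $O(Y^{2n})$, and we must count the choices for the $b_i$ and $m_i$. Partition $\{1,\ldots,2s\}$ into blocks according to the value of $b_i$. There are $O(1)$ partitions. Distinct elements of $\mathcal{P}$ generate distinct prime ideals, so a block $\mathcal{I}$ with common value $b$ satisfies
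\[
\sum_{i\in\mathcal{I}}\pm m_i^2\equiv0\pmod b,
\]
with the same signs as in $\nu$. Every non-zero multiple of $b$ has size at least $M>2Z$. Hence the elements $m$ with $0<|m|\leq Z$ are non-zero and distinct in the field $\cO/b\cO$. It follows that $j=\#\mathcal{I}$ is at least $2$, and that any $j-1$ of the $m_i$ in the block leave at most two choices for the last. Since $M/Z\leq M^{1/2}\leq M^{j/4}$, the number of choices for the block is
\[
\ll M^nZ^{n(j-1)}\leq(M^{1/4}Z)^{nj}.
\]
There are thus $O((M^{1/4}Z)^{2ns})$ choices with $\nu=0$.

Combining the two cases, and recalling that $M^s=X^{2/3}$, we obtain
\[
\Xi\ll Y^{2n}(\Lambda Z^n)^{2s}\bigl(M^{ns/2}+X^{\epsilon-n}M^{2ns}\bigr)\ll Y^{2n}(\Lambda Z^n)^{2s}X^{n/3+\epsilon}.
\]
By (\ref{ratio}), we have $(\Lambda Z^n/\Omega)^{2s}\leq X^{-n}U^{11s}$. Summing over $\tau\in\mathcal{S}$, we see that the number of pairs satisfying (\ref{large D}) is
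\[
\ll M^{8n}Y^{2n}X^{-2n/3+\epsilon}U^{11s}=X^{4n/3+\epsilon}M^{9n}U^{11s}.
\]
Here $M^{9n}=X^{0.03n}$ and $U^{11s}=X^{0.022}$. This number is therefore $O(X^{7n/5})$, as required.
\end{proof}

For $\alpha\in\T$, put
\[
\rho_{K,\lambda}(\alpha)=H^{-n}\,\#\{h\in\cO:\ 0<|h|\leq H,\ 6\alpha\lambda h\in\mathcal{B}\},
\]
and note that $\rho_{K,\lambda}(\alpha)\ll1$.

\begin{lemma}\label{shift}
Whenever $\alpha\in\mathfrak{k}$, one has
\[
F_{K,\lambda}(\alpha)\ll X^{3n/4+\epsilon}\bigl(U^{-1/8}+\rho_{K,\lambda}(\alpha)^{1/4}\bigr).
\]
\end{lemma}

\begin{proof}
Fix $\beta\in V$, and let $\Sigma$ be the sum over $z$ in (\ref{def F}). Given $b\in\mathcal{P}$, split $\Sigma$ into residue classes modulo $2b$, and let $\Sigma_b\geq0$ be the sum of the squared moduli of the pieces. Cauchy's inequality gives $|\Sigma|^2\ll M^n\Sigma_b$. Averaging over $b$, we deduce that
\begin{equation}\label{cauchy}
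|\Sigma|^2\ll(\log X)\sum_{b\in\mathcal{P}}\Sigma_b.
\end{equation}
A pair $z,z'$ with $z\equiv z'\pmod{2b}$ can be written uniquely as $z=y+bh$ and $z'=y-bh$, with $y,h\in\cO$. One then has
\[
z^3-z'^3=6bhy^2+2b^3h^3,\qquad |z|^2+|z'|^2=2|y|^2+2|bh|^2.
\]
Consequently $\sum_b\Sigma_b=\sum_{h\in\cO}\Upsilon(h)$, where
\[
\Upsilon(h)=\sum_{b\in\mathcal{P}}\exp(-|bh|^2/X^2)\,\psi(2\alpha\lambda h^3b^3+2\beta hb)\,\Theta(6\alpha\lambda hb).
\]

We have $\Upsilon(0)\ll M^nX^n$. Since $|bh|\gg M|h|$, the terms with $|h|>H$ contribute $O(1)$. The function $\exp(-|x|^2)$ is an average of characters $\psi(\zeta x)$ with respect to a Gaussian probability measure on $V$. The weight in $\Upsilon(h)$ may therefore be absorbed into the linear phase in $b$, and we obtain
\[
|\Upsilon(h)|\leq T(6\alpha\lambda h).
\]
Hence those $h$ with $0<|h|\leq H$ for which $6\alpha\lambda h$ is regular and lies outside $\mathcal{B}$ contribute $\ll H^n\Omega\ll X^{3n/2+\epsilon}U^{-1}$.

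Write $\rho=\rho_{K,\lambda}(\alpha)$. By Lemma \ref{mean square}, there remain $O(X^\epsilon H^n(U^{-1/2}+\rho))$ values of $h$. By Cauchy's inequality and (\ref{theta mean square}), their contribution is
\[
\ll X^{n+\epsilon}\bigl(M^nH^n(U^{-1/2}+\rho)\bigr)^{1/2}\ll X^{3n/2+2\epsilon}(U^{-1/4}+\rho^{1/2}).
\]
This dominates the earlier contributions, and all the bounds are uniform in $\beta$. The lemma now follows from (\ref{cauchy}).
\end{proof}

\section{Proof of Lemma \ref{minor}}\label{sec5}

We first show that a small subset of $\T^2$ meets the closed lines through the origin in small sets on average. For vectors in $\R^2$, we use $|\cdot|$ for the Euclidean norm.

\begin{lemma}\label{tubes}
Let $R\geq1$ and $0<\Delta<1/(2R)$, and let $\mathcal{A}\subset\T^2$ be a union of $J$ discs of radius $\Delta$. Then
\[
\sum_{\substack{\bu\in\Z^2\ \mathrm{primitive}\\|\bu|\leq R}}\mes\{\alpha\in\T:\ \alpha\bu\in\mathcal{A}\}\ll R^2J\Delta^2+(RJ\Delta)^{1/2}.
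\]
\end{lemma}

\begin{proof}
Let $\mathcal{A}'$ be the union of the concentric discs of radius $2\Delta$, so that $\mes(\mathcal{A}')\ll J\Delta^2$. For a primitive vector $\bu=(u_1,u_2)$, put $\bu^\perp=(-u_2,u_1)$. Let $\mathcal{T}_{\bu}$ be the set of $\boldsymbol{\xi}\in\T^2$ for which $\bu^\perp\cdot\boldsymbol{\xi}$ is within $\Delta|\bu|$ of an integer. The map
\[
(\alpha,w)\mapsto\alpha\bu+w\bu^\perp/|\bu|
\]
is a bijection from $\T\times[-\Delta,\Delta]$ to $\mathcal{T}_{\bu}$ with Jacobian $|\bu|$. It sends $(\alpha,w)$ into $\mathcal{A}'$ whenever $\alpha\bu\in\mathcal{A}$. Writing $\phi_{\bu}=(2\Delta|\bu|)^{-1}\mathbf{1}_{\mathcal{T}_{\bu}}-1$, we deduce that
\[
\mes\{\alpha\in\T:\ \alpha\bu\in\mathcal{A}\}\leq\frac{\mes(\mathcal{A}'\cap\mathcal{T}_{\bu})}{2\Delta|\bu|}=\mes(\mathcal{A}')+\int_{\mathcal{A}'}\phi_{\bu}.
\]
The Fourier coefficients of $\phi_{\bu}$ are supported on the non-zero multiples of $\bu^\perp$. Hence $\phi_{\bu}$ and $\phi_{\bu'}$ are orthogonal unless $\bu'=\pm\bu$, and
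\[
\int_{\T^2}\Bigl|\sum_{\bu}\phi_{\bu}\Bigr|^2\ll\sum_{\bu}(\Delta|\bu|)^{-1}\ll R/\Delta.
\]
The lemma follows on summing over $\bu$ and applying Schwarz's inequality.
\end{proof}

For $Q\geq1$, let $\mathfrak{M}(Q)$ be the set of $\alpha\in\T$ for which there are coprime rational integers $a,q$ with $1\leq q\leq Q$ and $|q\alpha-a|\leq QX^{-3}$. Put $\mathfrak{m}(Q)=\T\setminus\mathfrak{M}(Q)$. By Dirichlet's theorem and (\ref{CD}), for $1\leq Q\leq X^{3/2}$ one has
\begin{equation}\label{weyl}
\sup_{\alpha\in\mathfrak{m}(Q)}|f(\alpha)|\ll X^{2+\epsilon}(Q^{-1}+X^{-1})^{1/2}.
\end{equation}
The next lemma is our large values estimate.

\begin{lemma}\label{large values}
One has
\[
\mes\{\alpha\in\mathfrak{m}(X^{1.01}):\ |f(\alpha)|>X^{3/2-\delta}\}\ll X^{-1.09}.
\]
\end{lemma}

\begin{proof}
Take $\ell$ as in Lemma \ref{reduction}, and let $\mathcal{E}$ be the preimage of the set in question under $\alpha\mapsto\ell\alpha$. This map preserves measure on $\T$, so it suffices to bound $\mes(\mathcal{E})$.

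Let $\alpha\in\mathcal{E}$. By Dirichlet's theorem, there are coprime $d,r$ with $1\leq r\leq X^{2-1/200}$ and $|r\alpha-d|\leq X^{1/200-2}$. If $r<X^{1+1/200}$, then $\ell\alpha\in\mathfrak{M}(X^{1.01})$, which is impossible. Hence $\alpha\in\mathfrak{k}$. Put $\rho=\rho_{K,\lambda}(\alpha)$ in case (i) of Lemma \ref{reduction}, and $\rho=\rho_{\Q,\lambda_1}(\alpha)\rho_{\Q,\lambda_2}(\alpha)$ in case (ii). In either case, Lemma \ref{shift} gives
\[
X^{3/2-\delta}<|f(\ell\alpha)|\ll X^{3/2+\epsilon}(U^{-1/8}+\rho^{1/4}).
\]
Since $U^{-1/8}=X^{-5\delta/4}$, we conclude that $\rho\geq X^{-5\delta}$.

In case (i), use an integral basis to identify $\cO$ with $\Z^2$ and $V/\cO$ with $\T^2$, and consider the set $\mathcal{B}$ and the vectors $\bh=6\lambda h$. In case (ii), consider the set $\mathcal{B}\times\mathcal{B}\subset\T^2$ and the vectors $\bh=(6\lambda_1h_1,6\lambda_2h_2)$. By Lemma \ref{key}, the set concerned lies in a union $\mathcal{A}$ of $J\ll X^{14/5}$ discs of radius $\Delta\asymp X^{-2}$, and $\mathcal{A}$ does not depend on $\alpha$. Thus there is $R\asymp H$ such that, for each $\alpha\in\mathcal{E}$, at least $X^{-5\delta}H^2$ non-zero vectors $\bh\in\Z^2$ satisfy $|\bh|\leq R$ and $\alpha\bh\in\mathcal{A}$.

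Write $\bh=k\bu$ with $k\in\mathbb{N}$ and $\bu$ primitive. The number of vectors with $0<|\bh|\leq R$ and $k>X^{6\delta}$ is $O(X^{-6\delta}H^2)$, so we may discard them. The set of $\alpha$ with $\alpha k\bu\in\mathcal{A}$ has the same measure as the set with $\alpha\bu\in\mathcal{A}$. Integrating over $\mathcal{E}$ and applying Lemma \ref{tubes}, we obtain
\[
X^{-5\delta}H^2\mes(\mathcal{E})\ll X^{6\delta}\bigl(H^2X^{-6/5}+H^{1/2}X^{2/5}\bigr).
\]
As $H\geq X^{299/300}$, this gives $\mes(\mathcal{E})\ll X^{11\delta-1.095}\ll X^{-1.09}$.
\end{proof}

The rest of $\mathfrak{n}$ is handled by pruning.

\begin{lemma}\label{pruning}
Whenever $X^{1/10}\leq Q\leq X^{1.01}$, one has
\[
\int_{\mathfrak{M}(2Q)\setminus\mathfrak{M}(Q)}|f(\alpha)|^4d\alpha\ll X^{4.99}.
\]
\end{lemma}

\begin{proof}
Let $\alpha=a/q+z$, where $(a,q)=1$, $q\leq2Q$ and $q|z|\leq2QX^{-3}$. Take $g$ as in Lemma \ref{smoothing}, with $\mathcal{Q}(\bx)=|\bx|^2$. By Poisson summation,
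\[
g(\alpha,\bbeta)=\frac{X^2}{q^2}\sum_{\bc\in\Z^2}S(q,a,\bc)\int_{\R^2}\exp(-|\bx|^2)\,e\bigl(X^3z\Phi(\bx)+X(\bbeta-\bc/q)\cdot\bx\bigr)\,d\bx.
\]
Integration by parts shows that the integral is
\[
\ll\Bigl(1+\frac{X|\bbeta-\bc/q|}{1+X^3|z|}\Bigr)^{-3}.
\]
Since $q(1+X^3|z|)\ll Q$, the sum of these bounds over $\bc$ is $O((1+Q/X)^2)$, uniformly in $\bbeta$. It follows from (\ref{complete}) and Lemma \ref{smoothing} that
\[
f(\alpha)\ll X^{2.02+\epsilon}q_1^{-1}q_2^{-1/2}.
\]
If also $\alpha\notin\mathfrak{M}(Q)$, then (\ref{weyl}) gives $f(\alpha)\ll X^{2.005+\epsilon}Q^{-1/2}$. We use the first bound once and the second three times. The arcs with a given denominator have total measure $O(QX^{-3})$, and $\sum_{q\leq2Q}q_1^{-1}q_2^{-1/2}\ll(\log X)^2$. The integral in the lemma is therefore
\[
\ll X^{5.035+\epsilon}Q^{-1/2}\ll X^{4.99}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{minor}]
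We have $\mathfrak{n}\subseteq\mathfrak{m}(X^{1/10})$. The set $\mathfrak{m}(X^{1/10})\setminus\mathfrak{m}(X^{1.01})$ is covered by $O(\log X)$ sets of the kind treated in Lemma \ref{pruning}, and so it contributes $O(X^{4.99+\epsilon})$.

On $\mathfrak{m}(X^{1.01})$, the bound (\ref{weyl}) gives $f(\alpha)\ll X^{3/2+\epsilon}$. We apply (\ref{second moment}) on the part where $|f(\alpha)|\leq X^{3/2-\delta}$, and Lemma \ref{large values} on the remaining part. This yields
\[
\int_{\mathfrak{m}(X^{1.01})}|f(\alpha)|^4d\alpha\ll X^{3-2\delta}X^{2+\epsilon}+X^{6+\epsilon}X^{-1.09}\ll X^{5-\delta}.
\]
This proves Lemma \ref{minor}, and with it Theorems \ref{thm1} and \ref{thm2}.
\end{proof}

\end{document}
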